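\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Int}{\mathrm{Int}\,}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bQ}{\mathbb{Q}}
\begin{document}

\title{\textbf{3D crystal: its flat facets carry no extra monolayer}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bodineau, Schonmann and Shlosman proved that the low temperature Solid-On-Solid crystal has a flat facet, up to one possibly incomplete monolayer. We show that this monolayer does not occur. We then prove the same for the 3D canonical Ising model itself: all six facets of its random crystal are microscopically flat. This settles the flatness part of a conjecture of Shlosman.
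\end{abstract}

\section{Introduction}

Take the nearest neighbour Ising model on the torus $\mathbb{T}_N=(\mathbb{Z}/N\mathbb{Z})^3$ at a low temperature $\beta^{-1}$. Fix its magnetization per site at a value $b$ somewhat below the spontaneous magnetization $m^*$. The minus phase then gathers into a droplet, bounded by a contour $\Gamma$. After scaling by $1/N$ the droplet converges in $L^1$ to the Wulff shape \cite{B,CP,BIV}; see \cite{BI} for Hausdorff estimates on a coarse grained scale. The Wulff shape has six flat facets \cite{BFL,M}, and a horizontal interface imposed by boundary conditions is rigid \cite{D}. Neither fact says that $\Gamma$ has flat pieces. This was proposed in \cite{S}, and appears as Conjecture 1 in \cite{BSS}.

\begin{conjecture}\label{conj}
For $\beta$ large, with probability tending to $1$ as $N\to\infty$, there are six distinct planes $L_i$, two orthogonal to each axis, such that

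$i)$ $\mathrm{diam}(L_i\cap\Gamma)\ge C_1(\beta)\,\mathrm{diam}\,\Gamma$, where $C_1(\beta)\to\sqrt{2/3}$ as $\beta\to\infty$;

$ii)$ $\mathrm{Area}(L_i\cap\Gamma)\ge C_2(\beta)\,[\mathrm{diam}(L_i\cap\Gamma)]^2$, where $C_2(\beta)\to1/2$;

$iii)$ the limit shape of $L_i\cap\Gamma$ is given by a planar Wulff construction.
\end{conjecture}

At zero temperature this fails, because a volume which does not fit into a box has to be stored in an incomplete layer. Bodineau, Schonmann and Shlosman \cite{BSS} expected the failure to persist at positive temperature. They proposed a weaker Conjecture 2, in which one facet may be shared between two adjacent planes. They proved its analogue for the Solid-On-Solid (SOS) model: the second macroscopic layer from the top is almost full. They left open whether the first one is.

Monolayers have since been analysed in detail in models with few layers: an SOS surface coupled to Bernoulli bulk fields \cite{IS}, and an SOS surface above a wall \cite{CLMST}. Tilted Ising interfaces were recently shown to have Gaussian free field fluctuations \cite{LL}. The existence of microscopic facets of the Ising crystal is listed as open in \cite{IV,IS}, and we know of no later result on it, nor on the first SOS layer.

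We prove that the first SOS layer is almost full. We also prove parts $i)$ and $ii)$ of Conjecture \ref{conj} for the Ising model, and therefore Conjecture 2 of \cite{BSS}. Part $iii)$ is not proved here: we determine the area of a facet only up to a factor $1+O(1/\beta)$.

The reason why zero temperature is misleading is the following. At positive temperature the corners of the crystal are rounded on the macroscopic scale. They can absorb a volume of order $N^2$ at almost the same price per site as a complete layer, and an incomplete layer is more expensive. So the main task is to bound the price of a volume of order $N^2$. For this one must control the free energy to order $N$, whereas the $L^1$ theory gives it only up to $o(N^2)$.

For the SOS model we bridge this gap by a discrete convexity inequality. For the Ising model we slide a smaller, independent crystal through a corner of the given one, and transfer the piece which sticks out. The transfer is a cluster swap in the sense of Sheffield \cite{Sh}. Monolayers are then erased by a reflection move, which goes back to \cite{vB,HM}. Neither proof needs any information about the fluctuations of the rounded part.

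\section{Statement of the Main Results}

We write ``w.h.p.'' for ``with probability tending to $1$ as $N\to\infty$''. The positive constants $C,c$ are absolute. The constants $C_*,c_*$ may depend on $\beta$ and on other fixed parameters, but not on $N$. All of them may change from line to line, and $\beta$ is always large.

The SOS model is that of \cite{BSS}. The field $\varphi$ is integer valued on $\Lambda=\{1,\dots,N\}^2$ and vanishes outside. Its weight is $e^{-\beta H(\varphi)}$, where $H(\varphi)=\sum|\varphi_x-\varphi_y|$ is summed over the edges of $\mathbb{Z}^2$. Its volume is $V(\varphi)=\sum\varphi_x$. We fix $\lambda>0$ and condition on $V(\varphi)\ge\lambda N^3$. Put $D(\varphi,l)=\{x:\varphi_x\ge l\}$. Given $a(\beta)$, the First Facet $\mathbf{F}_1(\varphi)$ is the highest of these sets having at least $a(\beta)N^2$ sites, and the Second Facet $\mathbf{F}_2(\varphi)$ is the one below it. The main theorem of \cite{BSS} states that w.h.p.\ $|\mathbf{F}_2(\varphi)|\ge(1-a(\beta))N^2$.

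\begin{theorem}[First Facet]\label{sos}
There is a function $a(\beta)\to0$ such that, for $\beta$ large, w.h.p.\ every level $l\ge1$ satisfies either $|D(\varphi,l)|<a(\beta)N^2$ or $|D(\varphi,l)|\ge(1-a(\beta))N^2$, and
\[
|\mathbf{F}_1(\varphi)|\ge(1-a(\beta))N^2 .
\]
\end{theorem}

For the Ising model, with weight $\exp(\beta\sum\sigma_x\sigma_y)$, we identify $\sigma$ with its set $X$ of minus spins, and sites with closed unit cubes. The \textbf{contours} are the connected components of the boundary $\partial X$. A contour is \textbf{small} if its diameter is at most $\ln^2N$, and \textbf{large} otherwise.

As in \cite{BIV}, let $(\bar m,m^*)$ be the interval of magnetizations for which the minimizers of the macroscopic variational problem on the torus are the translates of a Wulff shape.\footnote{This is the range in which there is a crystal at all. The interval written in \cite{BSS} is slightly too long: at zero temperature a rod winding around the torus beats the cube once the volume fraction exceeds $(4/9)^3$.} We fix $b\in(\bar m,m^*)$ and condition on $|X|=n$, where $n/N^3\to(1-b)/2$. The linear size of the crystal is then
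\[
\ell=\Big(\frac{m^*-b}{2m^*}\Big)^{1/3}N .
\]

\begin{theorem}[Six Facets]\label{ising}
There is $\beta_0$ such that for all $\beta\ge\beta_0$ and all $b\in(\bar m,m^*)$ the following holds w.h.p. There is exactly one large contour $\Gamma$, and there are six distinct planes $L_i$, two orthogonal to each axis, with
\[
(1-C/\beta)\,\ell^2\le\mathrm{Area}(L_i\cap\Gamma)\le(1+C/\beta)\,\ell^2,\qquad i=1,\dots,6 .
\]
These planes satisfy $i)$ and $ii)$ of Conjecture \ref{conj}.
\end{theorem}

Not even a mesoscopic island lies on a facet.

\begin{theorem}[No Hairs]\label{hairs}
In the same setting, w.h.p.\ $\Gamma$ is within Hausdorff distance $o(N)$ of the boundary of a Wulff shape of volume $\ell^3$. Moreover, every connected component of the part of the crystal lying beyond $L_i$ has surface area at most $C_*\ln^2N$ and height at most $C_*\ln N$.
\end{theorem}

\section{Low temperature Ising crystal}

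In this section we isolate the property of the macroscopic crystal which is lost at zero temperature. Put $J=2\beta$. Let $\tau$ be the surface tension, extended to a convex homogeneous function on $\mathbb{R}^3$. Cerf and Kenyon \cite{CK} proved that, as $\beta\to\infty$,
\begin{equation}\label{ck}
\tau(u)=J|u|_1-\mathrm{ent}(u)+o(|u|_1).
\end{equation}
Here $\mathrm{ent}$ is the entropy of lozenge tilings. It is continuous and homogeneous, vanishes when a coordinate of $u$ vanishes, and is positive otherwise. The error is uniform in $u$, since $\tau-J|\cdot|_1$ is convex on each octant.

Hence the body $W_0=\{x:x\cdot u\le\tau(u)\ \forall u\}$ lies between the cubes $[-J+C,J-C]^3$ and $[-J-1,J+1]^3$. Let $W$ be its dilate of volume $1$. It lies between the centred cubes of sides $1\mp C/J$, and its surface energy is $w=3|W_0|^{1/3}=6J+O(1)$.

\begin{lemma}\label{touch}
There is $\bp\in\partial W$ such that for all $0<\ell'<\ell$ the subset $\ell'W+(\ell-\ell')\bp$ of $\ell W$ meets $\partial(\ell W)$ only within distance $C\ell'/J$ of $\ell\bp$.
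\end{lemma}

\begin{proof}
Let $\eta=\mathrm{ent}(1,1,1)/6$. By (\ref{ck}) the point $x=(J-\eta)(1,1,1)$ is not in $W_0$. A convex body is the intersection of its supporting half-spaces at regular points, that is, at points with a unique supporting plane. So the normal $u$ at some regular point satisfies $\tau(u)<x\cdot u\le(J-\eta)|u|_1$. By (\ref{ck}), $\mathrm{ent}(u)\ge\eta|u|_1/2$, and therefore $|u_i|\ge c|u|_1$ for all $i$.

The face $\{z\in W_0:z\cdot u=\tau(u)\}$ thus lies within distance $C$ of a corner of $[-J-1,J+1]^3$. The corresponding face of $W$ has diameter at most $C/J$. Let $\bp$ be its regular point found above. If $z\in W$ and $\ell'z+(\ell-\ell')\bp\in\partial(\ell W)$, then a supporting plane at this point contains $\ell\bp$ and $\ell z$. So $z$ belongs to this face.
\end{proof}

For a cube the lemma fails: a smaller cube touches a larger one along a whole side.

\section{Proof of the First Facet theorem}

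\subsection{Counting the contours}

This subsection serves both models. Two plaquettes are adjacent if they share a point. Planar contours are regarded as sets of vertical plaquettes in one layer. For a set $\Sigma$ of plaquettes with $k$ components put
\[
\Ent(\Sigma)=C_0|\Sigma|+\min\sum_{i=2}^k4\ln(1+|f_i-f_{i-1}|).
\]
The minimum is over all ordered choices of one plaquette $f_i$ from each component. If the absolute constant $C_0$ is large, then $\sum_\Sigma e^{-\Ent(\Sigma)}\le N^4$, the sum being over the subsets of a region with $O(N^3)$ plaquettes.

Suppose $\Sigma$ lies in a connected set of $A$ plaquettes. Walking around a spanning tree gives an order with $\sum|f_i-f_{i-1}|\le CA$. Since $\ln(1+x)\le t+xe^{-t}$, we get
\begin{equation}\label{ent}
\Ent(\Sigma)\le C\left(|\Sigma|+kt+Ae^{-t}\right)\qquad\text{for all }t\ge0 .
\end{equation}

\begin{lemma}\label{planar}
Let a family of disjoint planar contours lie in a connected set of $A\le N^4$ plaquettes. Suppose that every union $\Sigma$ of these contours satisfies $\theta|\Sigma|\le\Ent(\Sigma)+E$, where $\theta$ is large. Then

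(a) for $1\le R\le R'$, the contours of length in $[R,R']$ enclose a total area at most $CAe^{-c\theta R}+CR'E$;

(b) the contours of length at least $\ln N$ enclose a total area $y$ such that $4(\theta-C)\sqrt y\le E+C$.
\end{lemma}

\begin{proof}
Let $p_r$ be the total length of the contours of length at least $r$. There are at most $p_r/r$ of them. Taking $t=c\theta r$ in (\ref{ent}) gives $p_r\le CAe^{-c\theta r}+E$. Taking $r=\ln N$ and $t=4\ln N$ gives $(\theta-C)p_r\le E+C$. A contour $\gamma$ encloses an area at most $|\gamma|^2/16$. This proves (b), and (a) follows by summing $rp_r$ over $r=2^iR\le R'$.
\end{proof}

\subsection{Entropy of the rounded corners}

Put $M=N/(4\beta)$ and $h_0=1/M$, which is the price per site of a complete layer. In this subsection and the next one, $o(\cdot)$ refers to the limit $N\to\infty$ followed by $\beta\to\infty$, and $C_\lambda$ depends only on $\lambda$. Keeping only the horizontal edges in $H$, we see that
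\begin{equation}\label{tree}
\sum_\chi e^{-\theta H(\chi)}\le\exp(CN^2e^{-\theta}),\qquad\theta\ge1 .
\end{equation}

For a configuration $\psi\le L$ let $m(\psi)=LN^2-V(\psi)$ be its missing volume, and put
\[
\Xi_L(h)=\sum_{\psi\le L}\exp\{-\beta(H(\psi)-4NL)-h\,m(\psi)\}.
\]
The next lemma is an SOS counterpart of the approximation by plane partitions in \cite{CK}.

\begin{lemma}\label{corner}
Uniformly in $h\in[h_0,1.2h_0]$ and $0\le L\le C_\lambda N$,
\[
\ln\Xi_L(h)\le4\zeta(3)h^{-2}+o(M^2).
\]
If $L\ge\lambda N/3$, this is an equality.
\end{lemma}

\begin{proof}
Let $q=e^{-h}$. By MacMahon's formulas, the sum of $q^{|\pi|}$ over all plane partitions is $\prod_j(1-q^j)^{-j}\le\exp(\zeta(3)h^{-2})$. The sum over those fitting in a cube of side $k$ is
\[
\prod_{i,j\le k}\frac{1-q^{i+j+k-1}}{1-q^{i+j-1}} .
\]
For $k=\lfloor\min(\lambda,1)N/4\rfloor$ we have $hk\to\infty$, so this equals $\exp(\zeta(3)h^{-2}+o(M^2))$. Removing four such partitions from the top corners of the box $\Lambda\times[0,L]$ leaves a surface with $H=4NL$. This proves the lower bound.

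For the upper bound, let $G_l$, $1\le l\le L$, be the nearest neighbour component of $D(\psi,l)$ with more than $N^2/2$ sites, or the empty set if there is none. These sets are nested. Write $\psi=g+\chi$ with $g=\sum1_{G_l}$. Every other component $G$ of a level set $D(\psi,l)$, $l\ge1$, satisfies $h|G|\le0.85\beta|\partial G|$ by the isoperimetric inequality. So, with $m_l=N^2-|G_l|$, the weight of $\psi$ is at most
\[
e^{-0.15\beta H(\chi)}\prod_{l=1}^L\exp\{-\beta(|\partial G_l|-4N)-hm_l\}.
\]
By (\ref{tree}) the sum over $\chi$ contributes $e^{o(M^2)}$. An empty $G_l$ contributes a factor at most $1$.

We now encode a nonempty $G_l$. Let $\delta=\beta^{-1/4}$. Let the bounding rectangle of $G_l$ have sides $N-a_l$ and $N-b_l$. Then $|\partial G_l|=4N-2(a_l+b_l)+x_l$, where $x_l$ counts the boundary edges which are neither first nor last in their row or column. Mark these edges. Mark also a first or last edge if it is farther than $\delta N$ from the corresponding side of $\Lambda$. There are at most $x_l+2m_l/(\delta N)$ marks.

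For each corner $i$ of $\Lambda$, let $Y_{l,i}$ be the union of the rectangles at this corner which have sides at most $\delta N$ and miss $G_l$. These Young diagrams increase with $l$, so they form four plane partitions $\pi_i$.

The bounding rectangle, the oriented marks and the $Y_{l,i}$ determine $G_l$. Indeed, take a site of the rectangle which is not in $G_l$, and which is not in an empty segment delimited by marks or by a mark and a side. It is joined to a horizontal and to a vertical side by empty segments of length at most $\delta N$. As $G_l$ is connected, the site lies in some $Y_{l,i}$.

Since $a_l+b_l<0.6N$, at least $0.8N(a_l+b_l)$ sites lie outside both the bounding rectangle and the four corner squares of side $\delta N$. So $m_l\ge\sum_i|Y_{l,i}|+0.8N(a_l+b_l)$, and
\[
\beta(|\partial G_l|-4N)+hm_l\ \ge\ (1-\delta)h\sum_i|Y_{l,i}|+\beta x_l+\delta hm_l .
\]
The set $\Sigma$ of the marks of all levels lies on the graph of $g$, which has at most $C_\lambda N^2+\sum x_l$ plaquettes. By (\ref{ent}) with $t=3\ln\beta$,
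\[
\Ent(\Sigma)+|\Sigma|\le\sum_l(\beta x_l+\delta hm_l)+o(M^2).
\]
So the sum over the oriented marks contributes $e^{o(M^2)}$. The rectangles contribute $e^{O(N\ln N)}$. The four plane partitions contribute at most $\exp(4\zeta(3)(1-\delta)^{-2}h^{-2})$.
\end{proof}

\subsection{The price of volume}

Let $\mathcal{Z}(s)$ be the total weight of the configurations with $V\ge s$.

\begin{proposition}\label{sosprice}
Uniformly in $0\le v\le N^2$,
\[
\ln\mathcal{Z}(\lambda N^3-v)-\ln\mathcal{Z}(\lambda N^3)\le h_0v+o(\beta N).
\]
\end{proposition}

\begin{proof}
Put $s=\lambda N^3-v$ and $m_0=8\zeta(3)M^3$, and fix $\varepsilon\in(0,0.1)$.

\emph{The corners are rounded.} Take four plane partitions as in the lower bound above, of total volume $m$. Remove them from the box of height $\lceil(s+m)/N^2\rceil$. Summing over the partitions gives
\begin{equation}\label{low}
\mathcal{Z}(s)\ge\exp\{-h_0s+4\zeta(3)M^2-o(M^2)\}.
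\end{equation}
Condition on $V\ge s$. By (\ref{tree}) and (\ref{low}), w.h.p.\ $H\le C_\lambda N^2$. Let $L$ be the highest positive level with $|D(\varphi,L)|\ge(1-\beta^{-1/2})N^2$, or $0$ if there is none. Then w.h.p.\ $L\le C_\lambda N$.

Write $\varphi=\psi+\chi$ with $\psi=\min(\varphi,L)$. The isoperimetric inequality gives $h_0V(\chi)\le(\beta-\sqrt\beta/2)H(\chi)$. So, when $V(\varphi)\ge s$,
\[
e^{-\beta H(\varphi)}\le e^{-h_0s}\;e^{-\beta(H(\psi)-4NL)-h_0m(\psi)}\;e^{-\sqrt\beta H(\chi)/2}.
\]
Compare this with (\ref{low}), using (\ref{tree}) and Lemma \ref{corner}. First, w.h.p.\ $H(\chi)\le M^2$, so $V(\chi)\le NM^2$, which bounds $L$ from below. Second, the exponential Chebyshev inequality with $h$ slightly above $h_0$ bounds $m(\psi)$ from below. Thus w.h.p.
\begin{equation}\label{typ}
\lambda N/2\le L\le C_\lambda N,\qquad V(\chi)\le NM^2,\qquad m(\psi)\ge(1-\varepsilon)m_0 .
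\end{equation}

\emph{Freezing the facet.} Split all configurations with $L\ge1$ into classes, according to $L$, to $D=D(\varphi,L)$ and to the restriction of $\varphi$ to $D$. Within a class, $\varphi$ is an arbitrary function bounded above by $L-1$ on the set $B=\Lambda\setminus D$, and $|B|\le\beta^{-1/2}N^2$. Fix a class containing a configuration which satisfies $V\ge s$ and (\ref{typ}). Let $e^{-f(x)}$ be the weight of $\{V\ge x\}$ in this class.

Tilt the class by $e^{h_1V}$, where $h_1=(1+\varepsilon)h_0$. By the FKG inequality the tilted law dominates, on $B$, the law with partition function $\Xi_{L-1}(h_1)$. By Lemma \ref{corner} and the Chebyshev inequality, the latter law has w.h.p.\ a missing volume at most $(1-2\varepsilon)m_0$. So with tilted probability at least $1/2$ the volume lies in $[s+\varepsilon m_0/2,\,C_\lambda N^3]$. Hence some $s'$ in this interval satisfies
\begin{equation}\label{chord}
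f(s')-f(s)\le h_1(s'-s)+4\ln N .
\end{equation}

\emph{Convexity.} We use the following inequality of Klartag and Lehec \cite{KL}, in the form of \cite[Theorem 1.2]{HKS}. If nonnegative functions on $\mathbb{Z}^B$ satisfy
\[
g_1(\varphi)g_2(\varphi')\le g_3\big(\lfloor\tfrac{\varphi+\varphi'}2\rfloor\big)\,g_4\big(\lceil\tfrac{\varphi+\varphi'}2\rceil\big)\quad\text{for all }\varphi,\varphi',
\]
then $\sum g_1\sum g_2\le\sum g_3\sum g_4$.

The two rounded midpoints stay in the class. On each edge their gradients have the same sum as those of $\varphi$ and $\varphi'$, and differ by at most $1$. So the total energy does not increase. Rounding loses a volume at most $|B|/2$. Therefore $2f(\frac{x+x'-|B|}2)\le f(x)+f(x')$. By induction, using the steps $t\mapsto t/2$ and $t\mapsto(1+t)/2$,
\[
f\big((1-t)s+ts'-|B|\big)\le(1-t)f(s)+tf(s')\quad\text{for all dyadic }t\in[0,1].
\]
With (\ref{chord}) this gives $f(s+v)\le f(s)+h_1(v+|B|+1)+4\ln N$. The classes considered carry at least half of $\mathcal{Z}(s)$. We sum over them, and recall that $\varepsilon$ is arbitrary.
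\end{proof}

\subsection{End of the proof}

Let $\delta\beta N$ bound the error in Proposition \ref{sosprice}, where now $\delta=\delta(\beta)\to0$ and $\delta\ge1/\beta$. Call $U\subset\Lambda$ \emph{raised} if $\varphi$ is strictly higher inside $U$ across every edge of $\partial U$. Call it \emph{lowered} if $\varphi$ is strictly lower inside across every such edge.

Subtracting $1_U$ shows that a given $U$ is raised with probability at most $\exp(-\beta|\partial U|+h_0|U|+\delta\beta N)$. Adding $1_U$ shows that it is lowered with probability at most $e^{-\beta|\partial U|}$. So w.h.p.
\[
\beta|\partial U|\le\Ent(\partial U)+
\begin{cases}
h_0|U|+2\delta\beta N&\text{for all raised }U,\\
5\ln N&\text{for all lowered }U.
\end{cases}
\]

Let $D=D(\varphi,l)$ with $l\ge1$, and let $\bar D$ be $D$ with its holes filled. Unions of components of $\bar D$ are raised. Unions of maximal filled components of $\bar D\setminus D$ are lowered. We apply Lemma \ref{planar} with $A=3N^2$.

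The holes, and the components of $\bar D$ of perimeter below $\ln N$, have total area at most $Ce^{-c\beta}N^2$. If $xN^2$ is the area of the remaining components of $\bar D$, then
\[
4(\beta-C)\sqrt x\le4\beta x+3\delta\beta .
\]
Thus $\sqrt x-x\le C\delta$, so $x\le C\delta$ or $x\ge1-C\delta$. This is the dichotomy of Theorem \ref{sos}, with $a(\beta)$ a large multiple of $\delta$. By (\ref{typ}) with $v=0$, the First Facet is at a positive level, and the theorem follows.

\section{Proof of the Six Facets theorem}

The weight of $X$ is $e^{-J|\partial X|}$. Let $\bQ$ be the unconditioned Gibbs measure. Let $P_n$ be $\bQ$ conditioned on $|X|=n$, and put $F(n)=-\ln\bQ(|X|=n)$.

A sequence $n=n_N$ has \textbf{size} $\alpha$ if $n/N^3\to(1-m^*)/2+m^*\alpha^3$. We then write $\ell=\alpha N$. All sizes lie in the open interval $(0,\alpha_*)$ which corresponds to $b\in(\bar m,m^*)$. Comparison with a slab shows that $\alpha_*\le0.6$. We want to bound
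\[
\Delta(v)=\max_{0\le r\le v}\,[F(n)-F(n-r)],\qquad\bar\Delta(v)=\max_{|r|\le v}\,[F(n)-F(n+r)].
\]

Let $K=K(X)$ be obtained from $X$ by flipping the interiors of all small contours. Thus $\partial K$ is the union of the large contours, and $X$ agrees with $K$ at the sites adjacent to $\partial K$.

\subsection{A priori estimates}

We use the $L^1$ Wulff theorem on the torus, see \cite[Part 2]{BIV} and \cite{B,CP}. For $n$ of size $\alpha$ it states that
\[
\bQ(n\le|X|\le N^3-n)=\exp\{-w\ell^2+o(N^2)\}.
\]
Moreover, fix $\varepsilon>0$ and condition on this event. Then, outside a set of probability $e^{-c_*N^2}$, the averages of $\sigma$ over the cubes of a grid of mesh $\varepsilon N$ are within $\varepsilon$ of those of some translate of $\pm m^*(1-2\cdot1_{\ell W})$.

\begin{lemma}\label{crude}
Let $n$ have size $\alpha$.

(a) For $0\le r\le cN^3$ we have $F(n+r)\le F(n)+C_*(r^{2/3}+\ln N)$.

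(b) $F(n)=w\ell^2+o(N^2)$.

(c) There is $h(n)\in\mathbb{R}$ such that for $|r|\le N^{5/2}$
\[
F(n+r)\le F(n)+h(n)r+C_*(r^2N^{-3}+\ln N).
\]
\end{lemma}

\begin{proof}
(a) Some cube of side $\lceil(3r)^{1/3}\rceil$ has density of $X$ at most $1/3$. Flip its sites in lexicographic order until $|X|=n+r$. The flipped set has boundary at most $Cr^{2/3}$, and there are at most $N^C$ choices for it.

(b) The lower bound on $F$ is immediate. Applying the Wulff theorem to two sizes slightly below $\alpha$, we find $q\in[n-\varepsilon N^3,n]$ with $F(q)\le w\ell^2$. Now use (a).

(c) Pack the torus with disjoint $3\times3\times3$ blocks. Let $k$ be the number of block centres with no neighbour in $X$, and let $j$ of these belong to $X$. By finite energy, $j$ and $k-j$ exceed $c_*N^3$ outside a set of $\bQ$-probability $e^{-c_*N^3}$. So one such pair $(k,j)$ has $P_n$-probability at least $N^{-7}$. Changing only the spins at these centres gives
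\[
e^{F(n)-F(n+r)}\ge N^{-7}e^{-6Jr}\binom{k}{j+r}\Big/\binom kj .
\]
It remains to expand the logarithm to second order in $r$.
\end{proof}

By the Edwards--Sokal coupling \cite{ES}, $\bQ(\Sigma\subset\partial X)\le(2e^{-J})^{|\Sigma|}$ for every set $\Sigma$ of plaquettes. So the next lemma applies to $\Pi=\partial X$.

\begin{lemma}\label{dust}
Let $\Pi$ be a random set of plaquettes with $\Pr(\Sigma\subset\Pi)\le e^{-cJ|\Sigma|}$ for all $\Sigma$. Consider a random family of disjoint connected sets of sites. Suppose each has at most $N^{1.1}$ sites, fits in a cube of side $0.9N$, and has its boundary in $\Pi$. Then the family covers more than a tenth of a given cube $Q$ with probability at most $\exp(-N^{-0.4}|Q|/20)$.
\end{lemma}

\begin{proof}
The outer boundary $\gamma$ of a member is connected. The member has at most $N^{0.4}a(\gamma)$ sites, where $a(\gamma)=N^{-0.4}\min(N^{1.1},|\gamma|^{3/2})\le|\gamma|$. A plaquette lies on at most two of these boundaries. So the exponential of the sum of $a(\gamma)$ over the members meeting $Q$ has expectation at most
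\[
\exp\sum_\gamma(e^{a(\gamma)}-1)e^{-cJ|\gamma|/2}\le\exp(N^{-0.4}|Q|/20).
\]
Here $\gamma$ runs over the connected surfaces surrounding a site of $Q$. Now apply Markov's inequality.
\end{proof}

The same expansion over large contours shows that $e^{|\partial K|}$ has bounded $\bQ$-expectation. As $P_n\le e^{C_*N^2}\bQ$, under $P_n$ we have w.h.p.\ $|\partial K|\le C_*N^2$. By Lemma \ref{dust}, w.h.p.\ $X\sd K$ fills at most a fifth of each cube $Q$ of the grid of mesh $\varepsilon N$.

By the Wulff theorem and Lemma \ref{crude}(b), there is then a site $x$ such that $K$ has the majority in the cubes inside $x+\ell W$, and the minority in the cubes outside. The relative isoperimetric inequality gives $\sum_Q\min(|Q\cap K|,|Q\setminus K|)\le C\varepsilon N|\partial K|$. Hence, in $P_n$-probability,
\begin{equation}\label{L1}
\min_x|K\sd(x+\ell W)|=o(N^3).
\end{equation}

Finally, the map $X\mapsto X\sd D$ lowers $|\partial X|$ by $|\partial D|-2|\partial D\setminus\partial X|$, and it changes $|X|$ by at most $|D|$. A union bound gives the following Peierls estimate: w.h.p., for all $D\subset\mathbb{T}_N$,
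\begin{equation}\label{peierls}
J|\partial D|\le2J|\partial D\setminus\partial X|+\Ent(\partial D)+\bar\Delta(|D|)+C\ln N .
\end{equation}

\subsection{Estimates on the large contour}

We call $n$ \textbf{stable} if
\begin{equation}\label{stable}
\bar\Delta(v)\le C_*(v/N+\ln N)\qquad\text{for }v\le c_*N^3 .
\end{equation}
We will see that every sequence is stable. At first we know this only for special ones.

The derivative of $w\ell^2$ in $n$ is $\kappa/\ell$, where $\kappa=2w/(3m^*)=4J+O(1)$. For $i\in\{1,2\}$ call $n$ \textbf{$i$-tame} if
\[
F(n+r)\ge F(n)-\mu|r|\quad\text{for }|r|\le J^{-2}\ell^3,\qquad\text{where }\mu=(\kappa+i)/\ell .
\]
Tame sequences are stable, and they exist in every size. Indeed, given $n$ of size $\alpha$, let $n_0$ minimize
\begin{equation}\label{ekeland}
F(q)+\mu|q-n|\qquad\text{over }|q-n|\le2J^{-2}\ell^3 .
\end{equation}
By the Wulff theorem, $F(q)\ge F(n)-(\kappa+\frac12)(n-q)_+/\ell-o(N^2)$ in this range. So $n_0-n=o(N^3)$, and $n_0$ is $i$-tame by the triangle inequality.

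\begin{proposition}\label{geom}
Let $n$ be stable and $\varepsilon>0$. W.h.p.\ there is exactly one large contour $\Gamma$, and for some site $x$
\begin{equation}\label{sandwich}
x+(1-\varepsilon)\ell W\subset K\subset x+(1+\varepsilon)\ell W .
\end{equation}
If $n$ is tame, then w.h.p.\ also
\begin{equation}\label{density}
|\Gamma\cap Q|\le C\rho^2\quad\text{for every cube $Q$ of side }\rho\in[\ln N,\,J^{-2/3}\ell].
\end{equation}
\end{proposition}

\begin{proof}
We use the density argument from the theory of minimal surfaces. Take $z\in K$. Let $D_\rho$ be the component of $z$ in the intersection of $K$ with the cube of radius $\rho$ around $z$. Since $\partial K$ has only large contours, $|D_\rho|\ge\rho$ at $\rho=\lfloor\frac13\ln^2N\rfloor$.

Let $D$ be $D_\rho$ with its cavities filled. Then $\partial D$ is connected, and $|\partial D\setminus\partial X|\le|D_{\rho+1}|-|D_\rho|$. For $\rho\le c_*N$, stability gives $\bar\Delta(|D|)\le|\partial D|+C_*\ln N$. So (\ref{peierls}) and the isoperimetric inequality yield
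\[
|D_{\rho+1}|-|D_\rho|\ge|D_\rho|^{2/3}\qquad\text{for }\tfrac13\ln^2N\le\rho\le c_*N .
\]
Thus $K$ has density at least $c$ in every small macroscopic cube centred in $K$. The same holds for the complement of $K$. Together with (\ref{L1}) this gives (\ref{sandwich}), for arbitrarily small $\varepsilon$.

All large contours therefore lie in a thin shell. If there were two of them, $\gamma$ and $\gamma'$, then one of the sets $\Int\gamma$, $\Int\gamma'$, $\Int\gamma\sd\Int\gamma'$ would lie in the shell. Call it $D$. Then $\partial D\subset\partial X$ and $\Ent(\partial D)+\bar\Delta(|D|)\le C|\partial D|$, which contradicts (\ref{peierls}).

For (\ref{density}) apply (\ref{peierls}) to $D=K\cap Q$. Here $|\partial D\setminus\partial X|\le6\rho^2$ and $\bar\Delta(|D|)\le\mu\rho^3\le CJ\rho^2$. The set $\partial D\cup\partial Q$ is connected, so $\Ent(\partial D)\le C(|\partial D|+\rho^2)$.
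\end{proof}

\subsection{Exchange of volume between two crystals}

The next statement is the main step. It is essential that its constants do not depend on $\beta$.

\begin{proposition}\label{exchange}
Let $n$ be stable of size $\alpha$, and let $n'$ be tame of size $\alpha'<\alpha$. Put $\ell'=\alpha'N$, and let $0\le v=O(N^2)$. For $N$ large there is $r$ with $|r|\le C(\ell'/J)^2$ such that
\[
F(n+v)+F(n'-v+r)\le F(n)+F(n')+C\ell' .
\]
\end{proposition}

\begin{proof}
Let $d=C\ell'/J$ be four times the distance in Lemma \ref{touch}. Let $\mu$ be the slope in the tameness of $n'$, so that $\mu d\le C$. Let $B_t$ be the cube of side $td$ centred at $\ell\bp$, and let $B'$ be the cube of side $5d$ centred at $\ell'\bp$.

\medskip\noindent\emph{Step 1: the gas of small contours.}
Let $\mathcal{A}$ be a set of allowed small contours inside a cube of side $5d$. Let $\eta$ be a random family of disjoint contours from $\mathcal{A}$, with weights $e^{-J|\gamma|}$. Let $Y$ be obtained from a fixed set by flipping their interiors.

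Superimpose two independent such families $\eta$ and $\eta^*$, and call the components of their union \emph{groups}. By the Peierls argument, given disjoint groups of total area $k$ occur with probability at most $e^{-cJk}$. The \emph{hull} of a group is the set of sites which it surrounds. We need two standard consequences.

First, exchanging $\eta$ and $\eta^*$ within a maximal hull preserves their joint law. So $|Y|-|Y^*|$ is conditionally a sum of independent symmetric terms, each bounded by the volume of a hull. A group of area $k$ has a hull of volume at most $\min(k^{3/2},5dk)$. Hence, for $|t|\le2\mu$,
\begin{equation}\label{conc}
\mathbb{E}\,e^{t(|Y|-\mathbb{E}|Y|)}\le\mathbb{E}\prod\cosh(t|\mathrm{hull}|)\le e^{Ct^2d^3}.
\end{equation}
In particular, $\big||Y|-\mathbb{E}|Y|\big|\le N^{1.6}$ outside a set of probability $Ce^{-N^{0.1}}$.

Second, let $\eta^*$ be sampled with another allowed set $\mathcal{A}^*$. Take the contours of $\eta^*$ in the groups which contain a contour of $\mathcal{A}\sd\mathcal{A}^*$, and those of $\eta$ in all other groups. The result has the law of $\eta^*$. This is the disagreement coupling, cf.\ \cite{BM}.

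\medskip\noindent\emph{Step 2: the two crystals.}
For a configuration $X'$ put $K'=K(X')$, and let $\mathfrak{f}$ be the family of its small contours not contained in $B'$. Given $(K',\mathfrak{f})$, the remaining contours form under $\bQ$ a gas as above. Let $\mathcal{M}$ be the conditional $\bQ$-mean of $|X'|$. Under $P_{n'}$ we have $|\mathcal{M}-n'|\le|B'|$.

For $q$ in this range, concentration and tameness give
\[
\bQ(q\le\mathcal{M}<q+1)\le\exp\{-F(n')+\mu|q-n'|+o(N)\}.
\]
By (\ref{conc}), the conditional probability of $|X'|=n'$ is at most $\exp(-2\mu|\mathcal{M}-n'|+C\mu^2d^3)$. So, outside a set of $P_{n'}$-probability $e^{-c_*N}$,
\begin{equation}\label{mean}
|\mathcal{M}-n'|\le C\mu d^3\le Cd^2 .
\end{equation}

Fix $0<\varepsilon\ll\xi\ll1$, depending on $\beta$, $\alpha$ and $\alpha'$. Sample $X$ from $P_n$, conditioned on (\ref{sandwich}) with $x=0$. Independently sample $X'$ from $P_{n'}$, conditioned on (\ref{mean}) and on all conclusions of Proposition \ref{geom} with $x=0$. By translation invariance both conditions have probability at least $N^{-4}$.

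Let $u_0,\dots,u_k$ be a nearest neighbour path following the segment from $(\ell-\ell'-\xi N)\bp$ to $(\ell-\ell'+\xi N)\bp$. By Lemma \ref{touch} and compactness,
\begin{equation}\label{poke}
K'+u_0\subset K,\qquad(K'+u_i)\setminus K\subset B_1,\qquad B_4\subset B'+u_i\qquad\text{for all }i.
\end{equation}
Also $(K'+u_k)\setminus K$ contains a fixed cube of side $c_*N$.

\medskip\noindent\emph{Step 3: moving the second crystal piece by piece.}
Fix $i$, and put $e=u_{i+1}-u_i$ and $\Gamma'=\partial K'+u_i$. For a set $\Sigma$ of plaquettes let
\[
\mathrm{cost}(\Sigma)=\sum_{f\in\Gamma'}e^{-\mathrm{dist}(f,\Sigma)}.
\]
By (\ref{density}) and averaging, there is a box $B$ with $B_2\subset B\subset B_3$ whose faces cost at most $Cd$. In the same way, a box with longest side $\rho$ can be cut across the middle third of that side by a rectangle of cost at most $C\rho$.

Cut $B$ recursively in this manner, until all cells have sides at most $N^{0.1}$. Order the cells as the leaves of this binary tree. Let $S$ be the union of an initial segment of them. Then $\partial S$ is covered by $\partial B$ and by the cuts along one branch. The sizes of these cuts decrease geometrically, so
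\begin{equation}\label{cost}
\mathrm{cost}(\partial S)\le Cd .
\end{equation}
At most $N^{C\ln N}$ sets $S$ can ever arise. Put
\[
K^{i,S}=\big((K'+u_i)\setminus S\big)\cup\big((K'+u_{i+1})\cap S\big).
\]
Let $S$ grow from $\emptyset$ to $B$, then pass to $i+1$ and $S=\emptyset$, and so on. We obtain sets $K_s$, indexed by $0\le s\le N^5$, which lead from $K'+u_0$ to $K'+u_k$. The last set is repeated if necessary.

To $K_s=K^{i,S}$ add the contours $\mathfrak{f}+u_i$, which are far from $B$. Add also a gas of small contours inside $B'+u_i$, disjoint from $\partial K_s$ and from $\mathfrak{f}+u_i$. Call the resulting configuration $Y_s$. We link consecutive gases by the disagreement coupling. W.h.p.\ all groups in all these couplings have area at most $\ln^2N$. Then, in a neighbourhood of $B_1$, the sets $Y_s$ and $Y_{s+1}$ differ only inside one cube of side $CN^{0.1}$.

By (\ref{density}), $K_s$ and $K'+u_i$ differ in at most $Cd^2$ sites. Coupling their two gases directly shows that the conditional mean of $|Y_s|$ is within $Cd^2$ of $\mathcal{M}$. So by (\ref{conc}) and (\ref{mean}), w.h.p.
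\begin{equation}\label{vol}
\big||Y_s|-n'\big|\le Cd^2\qquad\text{for all }s .
\end{equation}

\medskip\noindent\emph{Step 4: the law of $Y_s$.}
We claim that for all $s$ and $Y$
\begin{equation}\label{law}
\Pr(Y_s=Y)\le e^{F(n')+C\ell'}\,\bQ(Y).
\end{equation}
Let $\Xi$ and $\Xi_s$ be the partition functions of the gases for $K'+u_i$ and for $K_s$. One choice of $(i,S,K',\mathfrak{f})$ contributes at most
\[
N^4e^{F(n')}\,\bQ(Y)\;e^{J(|\partial K_s|-|\Gamma'|)}\;\Xi/\Xi_s .
\]
Away from $\partial S$, the plaquettes of $\partial K_s$ correspond to those of $\Gamma'$, by the identity outside $S$ and by the shift $e$ inside $S$. So $|\partial K_s|-|\Gamma'|\le Cd$ by (\ref{cost}).

Next we use the cluster expansion \cite{KP}. The logarithm of the partition function is a sum of translation invariant weights $\Phi(\mathcal{C})$ over clusters of allowed contours. The sum of $|\Phi(\mathcal{C})|e^{\mathrm{diam}\,\mathcal{C}}$ over the clusters touching a given plaquette is at most $1$. Share the weight of each cluster forbidden by $\Gamma'$ equally among the plaquettes of $\Gamma'$ which it touches. Do the same for $\partial K_s$. The shares of two corresponding plaquettes at distance $\rho$ from $\partial S$ differ by at most $Ce^{-\rho}$. Hence $|\ln\Xi-\ln\Xi_s|\le Cd$.

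It remains to count the choices which lead to $Y$. Given $i$ and $S$, we explore the connected surface $\Gamma'$ from one of its plaquettes. At a plaquette farther than $5$ from $\partial S$, its neighbours in $\Gamma'$ can be read from $\partial Y$, because no added contour touches $\partial K_s$. By (\ref{cost}) there are at most $Cd$ other plaquettes, with boundedly many possibilities at each. So there are at most $3N^3e^{Cd}$ choices of $K'$, and $\mathfrak{f}$ is then determined. Since $Jd\le C\ell'$, this proves (\ref{law}).

\medskip\noindent\emph{Step 5: the swap.}
Let $\omega$ be an independent bond percolation with parameter $1-e^{-2J}$. For a pair $(X,Y)$, keep only the open bonds with both ends in $Y\setminus X$ or both ends in $X\setminus Y$. They split $X\sd Y$ into clusters.

Consider the joint weight of $X$, $Y$ and the kept bonds under $\bQ\otimes\bQ$. An edge inside $X\sd Y$ contributes $1-e^{-2J}$ if it is kept, and $e^{-2J}$ otherwise. An edge with one end in $X\sd Y$ contributes $e^{-J}$. So moving whole clusters from $Y$ to $X$ preserves the weight.

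Call a cluster of $Y_s\setminus X$ \emph{big} if it has more than $N^{1.1}$ sites. Let $T_s$ be the total volume of the big clusters. A site of $Y_s\setminus K_s$ or of $K\setminus X$ lies inside a small contour, which its cluster cannot cross. So by (\ref{poke}) the big clusters lie in $K_s\setminus K\subset B_1$, and $T_0=0$.

By Step 3, w.h.p.\ $|T_{s+1}-T_s|\le CN^{0.3}N^{1.1}$ for all $s$. For the last $s$, w.h.p.\ $T_s\ge c_*N^3$. To see this, apply Lemma \ref{dust} in the cube inside $(K'+u_k)\setminus K$. Take for $\Pi$ the union of $\partial X$, $\partial Y_s$ and the plaquettes dual to closed bonds. Then $X$, the complement of $Y_s$, and the clusters which are not big each cover at most a tenth of this cube. The lemma may be used because, by (\ref{law}), the law of $(X,Y_s)$ is at most $e^{C_*N^2}\bQ\otimes\bQ$.

Hence w.h.p.\ some $s$ satisfies both $v-N^{1.45}\le T_s\le v$ and (\ref{vol}). So there are deterministic $s$, $T\in[v-N^{1.45},v]$ and $|r|\le Cd^2$ such that
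\[
\Pr\big(T_s=T,\ |Y_s|=n'+r\big)\ge N^{-C}.
\]
On this event move all big clusters from $Y_s$ to $X$. There are $O(N^{0.9})$ of them, and the move can be undone if one site of each is known. So each image has at most $e^{o(N)}$ preimages. By (\ref{law}),
\[
N^{-C}\le\exp\{F(n)+F(n')+C\ell'+o(N)-F(n+T)-F(n'+r-T)\}.
\]
Finally, $F(n+v)\le F(n+T)+o(N)$ by Lemma \ref{crude}(a), and we absorb $v-T$ into $r$.
\end{proof}

\subsection{The price of volume}

\begin{proposition}\label{price}
Every sequence $n$ of size $\alpha$ is stable. Moreover, for each fixed $\alpha'<\alpha$, with $\ell'=\alpha'N$ and $N$ large,
\begin{equation}\label{sharp}
\Delta(v)\le(4J+C)\,v/\ell'+C\ell'\qquad\text{for all }v\le2N^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $n_0$ be the $2$-tame minimizer of (\ref{ekeland}), with slope $\mu$. Choose $1$-tame sequences $n_-$ and $n_+$ of sizes $\alpha_-<\alpha<\alpha_+$. Take these sizes so close to $\alpha$ that both slopes are at most $\mu-c_*/N$. Let $v=RN^2$, where $R$ is a large constant. We claim that $|n_0-n|\le2v$ for $N$ large.

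If $n_0<n-2v$, apply Proposition \ref{exchange} to $n_0$ and $n_-$. It gives
\[
F(n_0+v)\le F(n_0)+(\mu-c_*/N)v+CN .
\]
If $n_0>n+2v$, apply it to $n_+$ and $n_0$. It gives the same bound for $F(n_0-v+r)$, where $\mu|r|\le CN$. For $R$ large, either bound contradicts the minimality of $n_0$.

Consider now integers $q=n_0+O(N^2)$. Tameness gives $F(q)\ge F(n_0)-C_*N$. Lemma \ref{crude}(c) with $r=\pm N^2$ then shows that $|h(n_0)|\le C_*/N$. Hence $|F(q)-F(n_0)|\le C_*N$ for all these $q$, and therefore $|h(q)|\le C_*/N$.

Applying Lemma \ref{crude}(c) at $q=n+r$ proves (\ref{stable}) for volumes up to $N^2$. For larger volumes it follows from the tameness of $n_0$ and from $F(n)\le F(n_0)+C_*N$.

In particular, every sequence $n-v$ with $0\le v\le2N^2$ is stable. Apply Proposition \ref{exchange} to it and to a $1$-tame sequence of size $\alpha'$. This gives $F(n)-F(n-v)\le(\kappa+1)v/\ell'+C\ell'$. The bound is uniform in $v$, because we may take the worst $v$ for each $N$.
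\end{proof}

\subsection{Estimates on the caps}

The estimate (\ref{peierls}) loses an entropy proportional to area, so it cannot erase a monolayer. For this we use a reflection.

Let $\vartheta$ be the reflection in the layer $\{x_3=j\}$. Let $\Sigma$ be a set of vertical plaquettes of $\partial X$ in this layer. Denote by $v(\Sigma)$ the total volume of those nearest neighbour components of $X\cap\vartheta X$ which contain the minus site of a plaquette of $\Sigma$.

\begin{lemma}\label{reflect}
W.h.p., for all $j$ and all such $\Sigma$,
\[
(J-1)|\Sigma|\le\Ent(\Sigma)+\Delta(v(\Sigma))+C\ln N .
\]
\end{lemma}

\begin{proof}
As in \cite{vB}, put $s_x=(\sigma_x+\sigma_{\vartheta x})/2$ and $t_x=(\sigma_x-\sigma_{\vartheta x})/2$. Then $\sum\sigma_x\sigma_y=\sum(s_xs_y+t_xt_y)$. So, given $t$, the signs $s_x$ form under $\bQ$ an Ising ferromagnet on the set $\{t=0\}$, with $x$ and $\vartheta x$ identified.

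Open each edge with $s_xs_y=1$ with probability $1-e^{-J}$. The joint weight is then a function of $t$, multiplied by $e^J-1$ for each open edge.

Fix $\Sigma$ together with the minus side of each of its plaquettes. Flip to plus the open clusters of these minus sites, and open the edges dual to $\Sigma$. This map is injective, and it multiplies the weight by $(e^J-1)^{|\Sigma|}$. It removes at most $v(\Sigma)$ sites from $X$. So the $P_n$-probability that $\Sigma$ occurs with $v(\Sigma)=v$ is at most $2^{|\Sigma|}(e^J-1)^{-|\Sigma|}(v+1)e^{\Delta(v)}$. A union bound finishes the proof.
\end{proof}

From now on we fix a configuration which satisfies Proposition \ref{geom}, (\ref{peierls}) and Lemma \ref{reflect}. The rest of the argument is deterministic. We lift $K$ to $\mathbb{Z}^3$.

A \textbf{cap} of level $j$ is a component of $K\cap\{x_3\ge j\}$, as a union of closed cubes. Its \textbf{base} is its intersection with the layer $x_3=j$. The boundary of a cap is connected. Indeed, a boundary component touching the plane $x_3=j-\frac12$ is the outer boundary, and any other one would be the whole of $\Gamma$.

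Let $D$ be a union of $k$ caps of level $j$, with $|D|=o(N^3)$ and total base area $y$. Then $|\partial D\setminus\partial X|\le y$. If $\partial D$ lies in a connected set of at most $2A$ plaquettes, then (\ref{ent}), (\ref{peierls}) and stability give
\begin{equation}\label{cut}
|\partial D|-2y\le\frac CJ\big(y+kt+Ae^{-t}\big)+C_*\Big(\frac{|D|}N+\ln N\Big),\qquad t\ge0 .
\end{equation}
For $k=1$ the terms containing $t$ can be omitted. The left side is at least the number of vertical plaquettes of $\partial D$.

Next, take a path in $X\cap\vartheta X$ which starts at a boundary site of the base. This path and its mirror image both stay in $K$. Folding the path upwards therefore gives a path in $D$. So $v(\Sigma)\le|D\cup\vartheta D|=2|D|-y$ for every union $\Sigma$ of contours of the base. By Lemma \ref{reflect}, Lemma \ref{planar} applies to these contours with
\begin{equation}\label{E}
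\theta=J-1,\qquad E=\Delta(2|D|-y)+C\ln N\le C_*(|D|/N+\ln N).
\end{equation}

\begin{lemma}\label{smallcap}
A cap $D$ with $|D|\le N$ has $|\partial D|\le C_*\ln^2N$.
\end{lemma}

\begin{proof}
Put $A=|\partial D|$. Lemma \ref{planar} and (\ref{E}) give $y\le CAe^{-cJ}+C_*\ln^2N$, while (\ref{cut}) gives $A\le3y+C_*\ln N$.
\end{proof}

\subsection{End of the proof}

Let $j$ be the highest level which has a cap $D$ with $|D|>N$. Let $y$ be the area of its base, and let $A=|\partial D|\ge N^{2/3}$.

By Lemma \ref{smallcap}, all higher caps have height and base perimeter below $\ln^3N$. So $|D|\le2\min(A,N^2)\ln^3N$. For $D$ and its parts, the last term in (\ref{cut}) and the quantity $E$ in (\ref{E}) are therefore at most $AN^{-1/2}$. In particular $A\le3y$.

We first show that the volume $U=|D|-y$ above the base is small. For $1\le k\le\ln^3N$, let $y_k$ and $p_k$ be the area and the perimeter of the slice of $D$ at height $j+k$. Thus $U=\sum y_k$. Put $P=\sum kp_k$. The contours of this slice which are shorter than $k$ enclose an area at most $kp_k$. So Lemma \ref{planar}(a) gives
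\[
y_k\le kp_k+CAe^{-cJk}+AN^{-1/3}.
\]
The set $D\cap\{x_3\ge j+k\}$ consists of at most $p_k$ caps. Apply (\ref{cut}) to it with $t=cJk$, where $c$ is small. We get
\[
\sum_{i\ge k}p_i\le\frac CJ\,y_k+\frac12kp_k+CAe^{-cJk}+AN^{-1/2}.
\]
Summing both inequalities over $k$ gives
\[
U\le P+CAe^{-cJ},\qquad P\le CU/J+P/2+CAe^{-cJ}.
\]
Hence $U\le Ce^{-cJ}y$.

Now consider the base itself, and put $y'=2|D|-y=y+2U$. By Lemma \ref{planar}(a), its contours shorter than $\ln N$ enclose an area at most $Ce^{-cJ}y$. So Lemma \ref{planar}(b) gives
\begin{equation}\label{final}
(4J-C)\sqrt{y'}\le\Delta(y')+C\ln N .
\end{equation}
We have $N<y'\le2N^2$, so stability and (\ref{final}) force $y'\ge c_*N^2$. We may therefore use (\ref{sharp}) for finitely many values of $\alpha'$ only.

Suppose that $\sqrt{y'}\le\ell/4$. Choose $\ell'=2^{-i}\ell$, with $i\ge1$, between $2\sqrt{y'}$ and $4\sqrt{y'}$. Then (\ref{sharp}) and (\ref{final}) give $4J-C\le2J+C$, which is false. So $\sqrt{y'}>\ell/4$. Taking $\ell'=(1-1/J)\ell$, we obtain
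\[
4J-C\le(4J+C)\sqrt{y'}/\ell .
\]
Thus $y-U\ge(1-C/J)\ell^2$.

The plane $L=\{x_3=j+\frac12\}$ contains at least $y-U$ plaquettes of $\Gamma$. By (\ref{sandwich}), $K$ lies between two concentric cubes of sides $(1\mp C/J)\ell$. This gives the upper bound on the area of $L\cap\Gamma$. It also shows that $L$ lies above the smaller cube.

The same argument applies in all six directions, and the six planes are distinct. As $\beta\to\infty$, each $L_i\cap\Gamma$ fills almost all of a square of side $(1+C/J)\ell$. So its diameter is $(\sqrt2+o(1))\ell$, while that of $\Gamma$ is $(\sqrt3+o(1))\ell$. This proves $i)$ and $ii)$, and completes the proof of Theorem \ref{ising}.

\section{Proof of the No Hairs theorem}

The statement about the Hausdorff distance is (\ref{sandwich}), which applies by Proposition \ref{price}. The components of the crystal beyond $L$ are the caps of level $j+1$. By the choice of $j$ and Lemma \ref{smallcap}, their surface area is at most $C_*\ln^2N$. It remains to bound their height.

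Let $D_1\supset D_2\supset\cdots$ be nonempty caps of levels $j+1,j+2,\dots$ Let $S_k$ be the number of vertical plaquettes of $\partial D_k$, and let $p_k$ be the perimeter of the base of $D_k$. Then $S_k-S_{k+1}\ge p_k\ge4$. By (\ref{cut}) and the planar isoperimetric inequality,
\[
S_k\le p_k^2+C_*\ln N .
\]
So, as long as $S_k\ge2C_*\ln N$, the quantity $\sqrt{S_k}$ drops by at least $1/3$ at each level. Since $\sqrt{S_1}\le C_*\ln N$, this lasts for at most $C_*\ln N$ levels. After that $S_k$ drops by at least $4$ at each level, so at most $C_*\ln N$ levels remain. Theorem \ref{hairs} is proved.

\end{document}
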